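# Stronger inapproximability and sum-of-squares gaps for the traveling salesperson problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unless NP = ZPP, metric TSP has no polynomial-time 36/35-approximation and asymmetric TSP has no polynomial-time 24/23-approximation. The previous bounds were 111/110 and 75/74. Our reduction replaces consistency amplifiers by a global counting argument. We also prove unconditionally that the integrality gap lower bounds of 4/3 for tours and 3/2 for paths survive $o(\sqrt n)$ levels of the sum-of-squares hierarchy. Watson had asked for any nontrivial gap after two rounds of Sherali–Adams. For asymmetric TSP, a gap of 24/23 survives $\Omega(n)$ levels.

## 1. Introduction

All distances are nonnegative and satisfy the triangle inequality. TSP is the symmetric problem, ATSP is the asymmetric problem, and $n$ is the number of cities.

### Previous results

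**Hardness.** The NP-hardness threshold for TSP rose from 220/219 [PV] through 185/184 [Lam], 123/122 [KLS] and 117/116 [CC] to 111/110 [NRT]. For ATSP the best bound is 75/74 [KLS]. Algorithms achieve ratios slightly below 3/2 for TSP [KKO] and below 15 for ATSP [Vyg].

**Hierarchies.** The weakness of these hardness bounds motivated the study of lift-and-project gaps for the subtour LP.

- Cheung [Che] showed that the gap 4/3 survives $o(n)$ rounds of the Lovász–Schrijver operator $N_+$.
- Watson [Wat] deduced the same for the gap 3/2 of path TSP. He also proved a gap of 3/2 after one round for a weaker ATSP relaxation. He left open any nontrivial TSP gap after two rounds of Sherali–Adams, the obstacle being the global cut constraints.
- For the standard ATSP relaxation, Cheriyan, Gao, Georgiou and Singla [CGGS] proved a Sherali–Adams gap of $1+(1-\varepsilon)/(2d+3)$ at level $d$. This tends to 1, and their solutions are not positive semidefinite.

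### New results

**Theorem 1.** Unless NP = ZPP, there is no polynomial-time 36/35-approximation algorithm for TSP, and no polynomial-time 24/23-approximation algorithm for ATSP.

In both cases the excess over 1 is more than three times the previous record. Our reductions are randomized with one-sided error, whereas the earlier bounds assume only P ≠ NP.

**Theorem 2.** For every $d\ge2$ there are arbitrarily large unweighted graph metrics on which level $d$ of the sum-of-squares hierarchy over the subtour LP has integrality gap at least $4/3-O(d^2/n)$. For path TSP the corresponding bound is $3/2-O(d^2/n)$.

This answers Watson's question, and the constant 4/3 is optimal if the 4/3 conjecture holds. Compared with [Che, Wat], the hierarchy is stronger and the number of levels is smaller.

**Theorem 3.** There are arbitrarily large ATSP instances on which level $\Omega(n)$ of the sum-of-squares hierarchy over the standard LP has integrality gap greater than 24/23.

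### The idea behind Theorem 1

Earlier reductions attach an expander-like amplifier to each variable, so that inconsistent values never pay. The amplifiers account for most of the tour length, which dilutes the gap.

We represent a variable by a plain ring, in which inconsistency is cheap. However, a ring has few cheap configurations. We wire the rings to the parity checks at random and show that the cheap configurations are too few for any of them to satisfy nearly all checks. Soundness of the original equations is needed only to control the average bias of each ring.

The counting is in the spirit of Gallager's analysis of random parity-check codes [Gal]. Trevisan [Tre] used a different randomized reduction for bounded-occurrence problems.

## 2. Preliminaries

### Relaxations

Each LP has variables $x_e\in[0,1]$ on the complete graph or digraph. Below, $S$ ranges over nonempty proper sets of cities.

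- **TSP:** $x(\delta(v))=2$ and $x(\delta(S))\ge2$.
- **Path TSP:** the same, except that the right side is 1 at the endpoints $s,t$ and for cuts separating them.
- **ATSP:** $x(\delta^+(v))=x(\delta^-(v))=1$ and $x(\delta^+(S))\ge1$.

A *degree-$D$ pseudoexpectation* is a linear functional $\tilde{\mathbb E}$ on polynomials of degree at most $D$, taken modulo $x_e^2=x_e$, with $\tilde{\mathbb E}[1]=1$ and $\tilde{\mathbb E}[p^2]\ge0$ for $\deg p\le D/2$. Level $d$ of the hierarchy minimizes $\tilde{\mathbb E}[\text{cost}]$ over degree-$(2d+2)$ pseudoexpectations such that

- $\tilde{\mathbb E}[pf]=0$ for every LP equation $f=0$ and $\deg p\le2d+1$;
- $\tilde{\mathbb E}[p^2f]\ge0$ for every LP inequality $f\ge0$ and $\deg p\le d$.

This is at least as strong as $d$ rounds of Sherali–Adams [Lau].

### Required edges

Let $H$ be a graph with nonnegatively weighted arcs and undirected edges. Some undirected edges are *required*. A *route* is a closed walk that traverses every required edge, in either direction. Assume a route exists, and let $R(H)$ be the minimum weight of one. The following device is standard [PV, Lam, KLS].

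**Lemma 4.** Subdivide every required edge into $P$ equal pieces. Take the vertices of these paths as cities, with shortest-path distances. Then
$$(1-1/P)R(H)\le \mathrm{OPT}\le R(H).$$
The distances are symmetric if $H$ has no arcs.

*Proof.* Shortcutting a route gives the upper bound. Conversely, expand a tour into a closed walk in the subdivided graph. On the path of a required edge of weight $w$, the net number $\varphi$ of forward traversals is the same on every piece.

If $\varphi\ne0$, the walk pays at least $|\varphi|w$ there. Replace this part by $|\varphi|$ traversals of the edge in the net direction.

If $\varphi=0$, every used piece is used at least twice. At most one piece is unused, since all cities are visited. So the walk pays at least $2w(1-1/P)$. Replace this part by one traversal in each direction.

The resulting directed multigraph is connected and balanced, so it is a route. ∎

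### Parity equations

A *tripartite system* consists of equations $x_{v_1}\oplus x_{v_2}\oplus x_{v_3}=b$ with $v_j\in V_j$, for disjoint sets $V_1,V_2,V_3$. Call it *$\eta$-sound* if
$$\big|\mathbb E\,(-1)^b f_1(v_1)f_2(v_2)f_3(v_3)\big|\le\eta\qquad\text{for all } f_j:V_j\to[-1,1],$$
where the expectation is over a uniformly random equation.

**Lemma 5.** Fix $\eta>0$.

(a) It is NP-hard to distinguish tripartite systems in which a $1-\eta$ fraction of the equations can be satisfied from $\eta$-sound systems.

(b) For all large $N$ there is an $\eta$-sound system with $\Theta(N)$ equations and a degree-$\Omega(N)$ pseudoexpectation that gives value 0 to the failure indicator of every equation.

*Proof.* Consider ordinary systems with three distinct variables per equation, and replace soundness by "no assignment satisfies more than a $1/2+\delta$ fraction". For every $\delta>0$, statement (a) is then Håstad's theorem [Hås], and (b) is due to Grigoriev [Gri] and Schoenebeck [Sch].

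Take three copies of the variable set and all six orderings of each equation. Giving the copies equal values preserves assignments and pseudoexpectations. The form $T(f_1,f_2,f_3)$ in the definition of soundness is now symmetric. The polynomial $F(f)=T(f,f,f)$ is odd and multilinear, so $|F|\le2\delta$ on $[-1,1]$-valued functions. Polarization gives
$$|T(f_1,f_2,f_3)|=\frac1{48}\Big|\sum_{\epsilon\in\{\pm1\}^3}\epsilon_1\epsilon_2\epsilon_3\,F\Big(\sum_j\epsilon_jf_j\Big)\Big|\le\frac{8\cdot27\cdot2\delta}{48}=9\delta.$$
Take $\delta=\eta/9$. ∎

## 3. Randomly wired rings

Fix a tripartite system with $m$ equations, in which variable $v$ occurs $D_v\ge1$ times. Fix a parity $\pi\in\{0,1\}$ and a large constant $M$. We use two *types*, I and O.

**Checks.** Create $M$ checks for every choice of

- an equation $(v_1,v_2,v_3,b)$,
- a sign vector $(s_1,s_2,s_3)\in\{0,1\}^3$ with $s_1\oplus s_2\oplus s_3=b\oplus\pi$, and
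- a type vector $(\tau_1,\tau_2,\tau_3)\in\{(\mathrm O,\mathrm O,\mathrm I),(\mathrm I,\mathrm I,\mathrm O)\}$.

Each check has three *slots*. Slot $j$ has *class* $(v_j,s_j,\tau_j)$.

**Rings.** For each variable $v$, arrange $n_v=4MD_v$ *gadgets* in a cycle, alternately of types I and O. Join consecutive gadgets by *links*, alternately of signs 0 and 1. Each gadget also has two *taps*, one of each sign. The sign-$s$ tap of a type-$\tau$ gadget has class $(v,s,\tau)$.

There are $g=12Mm$ gadgets and $2g/3$ checks.

**Wiring.** Each class $(v,s,\tau)$ has $n_v/2$ taps and $n_v/2$ slots. Match them by a uniformly random bijection, independently for each class. Given a bit on every tap, a check *fails* if its three bits do not have parity $\pi$.

**Wires.** A *wire* consists of a link and the two taps of the same sign at its two gadgets. It joins two checks. An assignment $x$ *selects* the sign-$s$ wires of ring $v$ when $x_v\oplus s=1$. Every gadget then lies on exactly one selected wire. If exactly the taps of selected wires get bit 1, a check fails precisely when $x$ violates its equation.

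**Energy.** Let $Q$ be a finite set of integers. A *table* is a function
$$k:Q^2\times\{0,1\}^2\to[0,\infty]$$
such that $k(c_0,c_1,t_0,t_1)=\infty$ unless $c_0+c_1\equiv t_0+t_1$. All congruences are modulo 2.

A *configuration* gives each link a state in $Q$ and each tap a bit. For a penalty $u>0$, its *energy* is
$$\sum_{\text{gadgets}}k(c_0,c_1,t_0,t_1)+u\cdot\#\{\text{failed checks}\},$$
where $c_s$ and $t_s$ belong to the gadget's link and tap of sign $s$.

For $0<z<1$, define the $Q\times Q$ matrix
$$W(c_0,c_1)=\sum_{t_0,t_1}z^{k(c_0,c_1,t_0,t_1)}.$$
Let $W^=$ agree with $W$ where $c_0\equiv c_1$ and be zero elsewhere. Thus $W^=$ accounts for gadgets whose two tap bits are equal. We write $\|\cdot\|$ for the spectral norm.

**Lemma 6.** Suppose $\|W\|\le\lambda$ and $\|W^=\|\le\theta\lambda$, with $0<\theta\le1/10$. Let
$$\Delta'<\Delta:=\frac{\frac23\ln\frac2{1+z^u}-\ln\lambda-\theta^3}{\ln(1/z)}.$$
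For all sufficiently small $\eta>0$, all sufficiently large $M$, and every $\eta$-sound system, with probability at least 0.9 every configuration has energy greater than $\Delta'g$.

*Proof.* We bound the expectation of $Z=\sum z^{\text{energy}}$, where the sum is over all configurations.

*Step 1: a fixed configuration.* Let $\mu_{v,s,\tau}$ be the mean of $(-1)^{\text{bit}}$ over the taps of class $(v,s,\tau)$. Write
$$\mu_{v,s,\tau}=\gamma_{v,\tau}+(-1)^s\alpha_{v,\tau}.$$
Let $a_{v,\tau}$ be the fraction of type-$\tau$ gadgets of ring $v$ whose tap bits are equal. Then $|\alpha_{v,\tau}|\le1$ and $|\gamma_{v,\tau}|\le a_{v,\tau}$.

Within a class, the slots receive a uniformly random arrangement of the tap bits. This is the distribution of independent bits with the same mean, conditioned on their sum equalling its expectation. That value is a mode of the binomial distribution, so it has probability at least $1/(n_v+1)$. We may therefore treat all slot bits as independent, at the cost of a factor $\prod_v(n_v+1)^4$.

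Put $\rho=(1-z^u)/(1+z^u)\in(0,1)$. With independent bits, a check whose slots have means $\mu_1,\mu_2,\mu_3$ contributes to $\mathbb E\,z^{u\cdot\#\text{failed}}$ the factor
$$\frac{1+z^u}2\big(1+\rho(-1)^\pi\mu_1\mu_2\mu_3\big)\le\frac{1+z^u}2\exp\big(\rho(-1)^\pi\mu_1\mu_2\mu_3\big).$$
For a fixed equation and type vector, the average of $(-1)^\pi\mu_1\mu_2\mu_3$ over the four sign vectors is
$$(-1)^b\alpha_1\alpha_2\alpha_3+(-1)^\pi\gamma_1\gamma_2\gamma_3.$$
By soundness, applied to each type vector, the first terms sum to at most $\eta g$ over all checks. For the second terms, use $|\gamma_1\gamma_2\gamma_3|\le\frac13\sum_j|\gamma_j|^3$ and note that each pair $(v,\tau)$ occurs in $n_v$ slots. Hence
$$\mathbb E\,z^{u\cdot\#\text{failed}}\le e^{\eta g}\Big(\frac{1+z^u}2\Big)^{2g/3}\prod_v(n_v+1)^4\exp\Big(\frac{n_v}3\sum_\tau a_{v,\tau}^3\Big).\tag{1}$$

*Step 2: counting configurations of one ring.* Consider a ring of length $N$, and fix the two fractions $a_{\mathrm I},a_{\mathrm O}$. Put
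$$h_\tau=4(a_\tau-\theta)_+,\qquad W_\tau=W+(e^{h_\tau}-1)W^=.$$
Hoeffding's lemma gives
$$\|W_\tau\|\le\lambda(1-\theta+\theta e^{h_\tau})\le\lambda e^{\theta h_\tau+h_\tau^2/8}.$$
So the sum of $z^{\sum k}$ over ring configurations with these fractions is at most
$$e^{-\frac N2\sum_\tau h_\tau a_\tau}\operatorname{tr}\big((W_{\mathrm I}W_{\mathrm O}^{\mathsf T})^{N/2}\big)\le|Q|\,\lambda^N\exp\Big(-N\sum_\tau(a_\tau-\theta)_+^2\Big).\tag{2}$$

For $0\le a\le1$ we have
$$a^3/3-(a-\theta)_+^2\le\theta^3/2.\tag{3}$$
This is clear for $a\le\theta$. For $a=\theta+\delta$ with $0<\delta\le1$, the left side is at most
$$\theta^3/3+\theta^2\delta-\delta^2/2\le\theta^3/3+\theta^4/2\le\theta^3/2.$$

*Step 3: summing.* Ring $v$ has at most $(n_v+1)^2$ possible pairs of fractions. Combining (1), (2) and (3) gives
$$\mathbb EZ\le e^{\eta g}z^{\Delta g}\prod_v|Q|(n_v+1)^6\le e^{2\eta g}z^{\Delta g}.$$
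The last inequality holds for large $M$ because $n_v\ge4M$.

A configuration of energy at most $\Delta'g$ forces $Z\ge z^{\Delta'g}$. If $3\eta\le(\Delta-\Delta')\ln(1/z)$, Markov's inequality bounds the probability of this by $e^{-\eta g}$. This is at most 0.1 for large $M$. ∎

In both applications $W$ is symmetric and nonnegative. To prove $\|W\|\le\lambda$, it then suffices to give a positive vector $\xi$ with $W\xi\le\lambda\xi$.

## 4. Proof of Theorem 1 for TSP

Take $\pi=0$ and build an undirected graph $H$ as follows.

- Each check is a vertex, joined to a common *hub* by an edge of weight 100.
- Each gadget is a 4-cycle on $p_0,p_1,q_1,q_0$. Its *rungs* $p_0p_1$ and $q_0q_1$ have weight 5. Its *sides* $p_0q_0$ and $p_1q_1$ have weight 2.
- The sign-$s$ tap is an edge of weight 4 from $p_s$ to its check.
- A sign-$s$ link is an edge of weight 4 between the vertices $q_s$ of its two gadgets.

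Only the rungs are required.

### Completeness

The checks and wires form a cubic multigraph with $g$ edges. Call the wiring *good* if at most $\eta g$ wires lie on cycles of length at most $1/\eta$ in this multigraph. This can be tested in polynomial time.

Exploring the radius-$\lceil1/\eta\rceil$ neighborhood of a wire exposes $O_\eta(1)$ tap–slot pairs. Each new partner is uniform among at least $2M-O_\eta(1)$ options. So the exploration closes a cycle with probability $O_\eta(1/M)$. By Markov's inequality, the wiring is good with probability at least 0.9 when $M$ is large.

Suppose the wiring is good and an assignment violates at most an $\eta$ fraction of the equations. For each selected wire of sign $s$, take its two taps, its link, and the path $p_s\,p_{1-s}\,q_{1-s}\,q_s$ in both its gadgets. This covers every rung and costs $4+12+2=18$ per gadget.

The odd-degree vertices are exactly the failed checks. Join each of them to the hub. Their number is even, so all degrees become even.

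Every nontrivial component not containing the hub is now a cycle of wires. At most $\eta g$ of these have length at most $1/\eta$, and at most $\eta g$ are longer. Join each to the hub by a doubled edge. This gives
$$R(H)\le(18+500\eta)g.\tag{4}$$

### Soundness

Take any route. Give each link and tap the parity of its multiplicity, so that $Q=\{0,1\}$. A failed check uses its hub edge an odd number of times.

Call a tap, link or hub edge *spare* if its multiplicity is positive and even. The route pays at least 8 on each spare edge. Delete the spare edges from the route's multigraph, and call the resulting components *pieces*. A rooted spanning tree on the pieces assigns a distinct spare edge to every piece but one.

Give each gadget two charges:

- an *inner charge*, equal to the route's weight on its 4-cycle plus 8 for each piece contained in the gadget;
- an *outer charge*, equal to 4 for each odd tap plus 2 for each odd link.

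Then
$$\text{weight of the route}+8\ \ge\ \text{total charge}+100\cdot\#\{\text{failed checks}\}.\tag{5}$$

Let $T$ be the set of vertices of a gadget whose tap or link is odd. The odd edges of the 4-cycle have odd degree exactly on $T$. So $|T|$ is even, and there are two complementary possibilities for these edges. An odd rung costs at least 5 and an even rung at least 10. This gives the following bounds, where $k$ is the sum of the two charge columns minus 18.

| $T$ | inner charge at least | outer charge | $k$ |
|---|---|---|---|
| $\{p_s,q_s\}$ | 12 | 6 | 0 |
| $\{p_s,q_{1-s}\}$ | 17 | 6 | 5 |
| $\{q_0,q_1\}$ | 19 | 4 | 5 |
| $\{p_0,p_1\}$ | 19 | 8 | 9 |
| all four vertices | 10 | 12 | 4 |
| $\emptyset$ | 22 | 0 | 4 |

The inner charges are verified as follows.

- **Row 1.** Either both rungs and one side are odd, or both rungs are even.
- **Row 2.** One rung and one side are odd, and the other rung is even.
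- **Rows 3 and 4.** Exactly one rung is even, so the rungs cost at least 15. The two sides have equal parity. Either they cost at least 4, or both are unused and the rung disjoint from $T$ is a piece.
- **Row 5.** Both rungs are used.
- **Row 6.** Either all four edges are odd or both rungs are even, which costs at least 14. The gadget also contains a piece.

By (5), $R(H)$ is at least $18g-8$ plus the minimum energy for this table with $u=100$. For $z=1/2$,
$$W=\begin{pmatrix}z^4+z^9&1+z^5\\1+z^5&z^4+z^5\end{pmatrix}=\frac1{512}\begin{pmatrix}33&528\\528&48\end{pmatrix}.$$
The vector $\xi=(70,71)$ shows $\|W\|\le\lambda:=1.1105$. Also $\|W^=\|=48/512\le0.085\lambda$. With $\theta=0.085$,
$$\Delta>\frac{0.46209-0.10482-0.00062}{0.69315}>0.5145.$$
By Lemma 6, for an $\eta$-sound system we have, with probability at least 0.9,
$$R(H)\ge18.5145\,g-8.\tag{6}$$

### The reduction

We have $18\cdot36/35<18.5143$. Choose $\eta$ small and $P,M$ large. By Lemma 4, the optimal tour length under (6) exceeds
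$$B:=\tfrac{36}{35}(18+500\eta)g.$$

Suppose a 36/35-approximation algorithm exists. Given a system from Lemma 5(a), sample a wiring. Accept if the wiring is not good, or if the algorithm returns a tour of length at most $B$.

By (4), nearly satisfiable systems are always accepted. Sound systems are rejected with probability at least 0.8. Hence NP ⊆ coRP, which implies NP = ZPP. ∎

## 5. Asymmetric TSP

Take $\pi=1$ and build $H$ as follows.

- Each check is a vertex, joined to a common hub by a required edge of weight 1.
- Each gadget is a required edge $p_0p_1$ of weight 1.
- The sign-$s$ tap is an arc of weight 0. It runs from its check to $p_s$ for type I, and from $p_s$ to its check for type O.
- A sign-$s$ link is an arc of weight 2. It runs from $p_{1-s}$ in its type-I gadget to $p_{1-s}$ in its type-O gadget.

A wire together with its two gadget edges is a directed path of weight 4 from one check to another.

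### Proof of Theorem 1 for ATSP

**Completeness.** Given any assignment, take its $g/2$ selected wires. Join their ends at each check by the following rules.

1. If all three taps are selected, join one arriving wire to one departing wire. Join slot 2 to slot 3 for type vector (O,O,I), and slot 3 to slot 1 for (I,I,O).
2. Join every other selected wire end to the hub along the check's required edge.
3. If no tap is selected, add the walk hub–check–hub.

A wire of a variable in $V_j$ uses slot $j$ at both ends. So rule 1 concatenates wires only in the order $V_2,V_3,V_1$. We obtain hub-to-hub walks, called *trips*, each containing at most three wires.

The trips cover all required edges. A check's edge is used once if the check passes and twice if it fails. Thus the trips form a route of weight exactly
$$\tfrac83g+\#\{\text{failed checks}\}.\tag{7}$$

**Soundness.** Take any route. Let $C_s$ and $T_s$ be the multiplicities of a gadget's link and tap of sign $s$. The route must enter and leave the gadget, so
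$$C_0+C_1=T_0+T_1\ge1.$$
By degree parity at $p_0$, the gadget's edge is used at least twice if $T_0\equiv C_1$. Similarly, a check's edge is used at least twice if its tap multiplicities have even sum.

Let $t_s=T_s\bmod2$. Give a link state 0 if it is unused, state 1 if its multiplicity is odd, and state 2 otherwise. Charge half of each link's cost to each of its gadgets. The route then weighs at least $8g/3$ plus the energy, with $u=1$ and
$$k(c_0,c_1,t_0,t_1)=c_0+c_1-1+\mathbf 1[t_0\equiv c_1].$$
Here $k=\infty$ instead if $c_0=c_1=0$ or if $c_0+c_1\not\equiv t_0+t_1$. Therefore
$$W=(1+z)\begin{pmatrix}0&1&z\\1&z&z^2\\z&z^2&z^3\end{pmatrix}.$$

Take $z=1/16$. The vector $\xi=(1,\,1.03,\,1.03z)$ shows $\|W\|\le\lambda:=1.1$. Row sums give $\|W^=\|\le(1+z)(z+z^3)\le0.07\lambda$. With $\theta=0.07$,
$$\Delta>\frac{0.4216-0.0954-0.0004}{2.773}>0.117.$$
By Lemma 6, for an $\eta$-sound system we have, with probability at least 0.9,
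$$R(H)\ge(\tfrac83+0.117)g.\tag{8}$$

Since $\frac83\cdot\frac1{23}<0.116$, the ratio of (8) to $(8/3+\eta)g$ exceeds 24/23 for small $\eta$. Lemma 4 and Lemma 5(a) finish the proof as in Section 4. ∎

### Proof of Theorem 3

Take a system from Lemma 5(b), and fix a wiring satisfying (8). Apply Lemma 4 with a constant $P$ large enough that $\mathrm{OPT}>\frac{24}{23}\cdot\frac83g$.

Call a function of the assignment *local* if it depends on $O(1)$ variables. A nonnegative local function is the square of a constant-degree polynomial, namely its pointwise square root.

Index each trip by its first check and the slot of its first wire, using a fourth value for trips without wires. There are $r=8g/3$ possible indices. Replace the hub city by copies $h_1,\dots,h_r$ at mutual distance zero, and put $h_{r+1}=h_1$. This leaves OPT unchanged, and $n=\Theta(N)$.

For each assignment, define a Hamiltonian cycle as follows. Give each non-hub city to the lowest-indexed trip that visits it. *Segment* $i$ starts at $h_i$, visits the cities given to trip $i$ in order of first visit, and ends at $h_{i+1}$. If trip $i$ is absent, the segment is a single arc.

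Trips have bounded length, and all degrees in $H$ other than the hub's are bounded. So segment $i$ is local for each fixed $i$. The segment containing any fixed non-hub city is also local. In particular, the indicator $X_e$ that the cycle uses arc $e$ is local.

Substitute $X_e$ for $x_e$ and apply the pseudoexpectation of Lemma 5(b). This gives a pseudoexpectation of degree $\Omega(n)$ on the arc variables. The Boolean and degree equations hold for every assignment, so they hold as polynomial identities.

Now fix a cut $S$. If $S$ separates the hub copies, choose a segment from some $h_i\in S$ to $h_{i+1}\notin S$. Otherwise, fix a city on the opposite side from the hub copies and choose the segment containing it. For every assignment, the chosen segment has an arc leaving $S$. Let $Y_e$ indicate its arcs. Then
$$X(\delta^+(S))-1=\big(Y(\delta^+(S))-1\big)+\sum_{e\in\delta^+(S)}(X_e-Y_e).$$
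Each term is a nonnegative local function, and hence a square. This proves the lifted cut constraints.

Finally, the weight of trip $i$ minus the length of segment $i$ is nonnegative and local. By (7), the cost has pseudoexpectation at most $8g/3$. ∎

## 6. Proof of Theorem 2

We use instances of the kind in [Che, Wat], namely two cliques joined by long paths. The parity obstruction is hidden by the following result.

**Grigoriev's theorem** [Gri]; see also [Pot]. For odd $K$ there is a degree-$\Omega(K)$ pseudoexpectation $\tilde{\mathbb E}_y$ on variables $y_{ii'}$, indexed by the edges of the complete graph on $K$ vertices, that satisfies the perfect matching equations $\sum_{i'\ne i}y_{ii'}=1$.

Choose an odd $K=O(d)$, with $K\ge5$, for which this degree is at least $2d+2$. Put $L=6d$.

### The construction

Take two *clusters*, each with vertex set $\mathbb Z_K\times\{0,\dots,L\}$. The second coordinate is the *layer*. For $i=0,1,2$, join the two copies of $(i,0)$ by a path. The three paths are disjoint, and their lengths are chosen later.

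Let $\beta_1,\dots,\beta_L$ be independent uniform bits. Substitute for the edge variables as follows, using the same $\beta$ and $y$ in both clusters.

- Put 1 on the three paths, and on a fixed perfect matching of the remaining $K-3$ vertices of each layer 0.
- For $1\le j\le L$, put $1-\beta_j$ on the edge from $(i,j-1)$ to $(i,j)$. Put $\beta_j$ on the edge from $(i,j-1)$ to $(i+1,j)$.
- Put $y_{ii'}$ on the edge from $(i,L)$ to $(i',L)$.
- Put 0 on all other edges.

Let $\tilde{\mathbb E}=\mathbb E_\beta\tilde{\mathbb E}_y$ after this substitution. It is a degree-$(2d+2)$ pseudoexpectation satisfying the degree equations. The lifted bounds $0\le x_e\le1$ hold because $x_e$ and $1-x_e$ equal their own squares.

**Lemma 7.** For every nonempty proper set $S$ and every polynomial $p$ of degree at most $d$,
$$\tilde{\mathbb E}\big[p^2\,(x(\delta(S))-2)\big]\ge0.$$

*Proof.* Call a layer *split* if it meets both $S$ and its complement.

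*Case 1: every layer of some cluster is split.* Let $f_j(\beta_j)$ count the chosen edges between layers $j-1$ and $j$ of that cluster that cross the cut. The two possible matchings together form one cycle through both layers, so $f_j(0)+f_j(1)\ge2$. Put $\chi_j=(-1)^{\beta_j}$. Since $f_j$ takes nonnegative integer values,
$$f_j\ge1+\sigma_j\chi_j\qquad\text{for some }\sigma_j\in\{-1,0,1\}.$$

Expand $p=\sum_{|J|\le d}\chi_J\,p_J(y)$, where $\chi_J=\prod_{j\in J}\chi_j$. The form $\langle q,q'\rangle=\tilde{\mathbb E}_y[qq']$ is positive semidefinite, and $\tilde{\mathbb E}[p^2]=\sum_J\|p_J\|^2$. Hence
$$
\begin{aligned}
\sum_j\big|\tilde{\mathbb E}[\chi_jp^2]\big|
&\le\sum_j\sum_{J\ni j}2\big|\langle p_J,p_{J\setminus j}\rangle\big|\\
&\le\sum_j\sum_{J\ni j}\Big(3\|p_J\|^2+\tfrac13\|p_{J\setminus j}\|^2\Big)\\
&\le(3d+L/3)\,\tilde{\mathbb E}[p^2]=5d\,\tilde{\mathbb E}[p^2].
\end{aligned}
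$$
All other cut edges contribute nonnegatively. Therefore
$$\tilde{\mathbb E}[p^2x(\delta(S))]\ge(L-5d)\,\tilde{\mathbb E}[p^2]\ge2\,\tilde{\mathbb E}[p^2].$$

*Case 2: each cluster has an unsplit layer.* Fix one such layer in each cluster. We prove the inequality for each fixed $\beta$.

The edges of value 1 partition the cities into paths, which we call *strands*. Their endpoints are exactly the layer-$L$ vertices. Every strand meets one of the two fixed layers, and three strands meet both.

If at least two strand edges cross the cut, then $x(\delta(S))-2$ is a nonnegative constant plus a sum of variables $y_{ii'}$, and we are done. This happens in particular when the two fixed layers are on opposite sides of the cut.

Otherwise, replacing $S$ by its complement if necessary, both fixed layers lie outside $S$. Every strand meeting $S$ then has a cut edge. Since at most one strand edge is cut, $S$ is a proper end segment of one strand. It contains exactly one layer-$L$ vertex, say $(i,L)$. Thus
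$$x(\delta(S))-2=\sum_{i'\ne i}y_{ii'}-1,$$
and its product with $p^2$ has value zero under $\tilde{\mathbb E}_y$. ∎

### The gap for tours

Make each cluster a clique, give each path $\ell\ge2$ edges, and use the graph metric. Then $n=3\ell+O(d^2)$. All edges in the support have length 1, so the relaxation has value at most $n$.

Consider a closed walk visiting all cities. The multiplicities along each of the three paths have a common parity. An odd path costs at least $\ell$. An even path costs at least $2\ell-2\ge\ell$, because at most one of its edges is unused. The number of odd paths is even, so $\mathrm{OPT}\ge4\ell-2$. The gap is at least $4/3-O(d^2/n)$.

### The gap for paths

Following Watson's reduction, we delete an edge of value 1. Give two paths $\ell$ edges each. Give the third path three edges, with interior vertices $s,t$. Delete $st$ from the graph, and substitute 0 instead of 1 for $x_{st}$. The tour constraints already verified become exactly the path constraints.

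The relaxation has value at most $n-1=2\ell+O(d^2)$. In a spanning $s$–$t$ walk, exactly one of the two long paths is odd, so $\mathrm{OPT}\ge3\ell-2$. The gap is at least $3/2-O(d^2/n)$. ∎
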